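\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bd}{\partial\Omega}
\newcommand{\cl}{\overline{\Omega}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[$p$-Harmonic Measures]{The $p$-Harmonic Measures are Mutually Singular}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a bounded Lipschitz domain in $\R^{n}$, or more generally a chord-arc domain, we construct pairwise disjoint boundary sets $E_{p}$, $1<p<\infty$, such that the complement of $E_{p}$ has $p$-harmonic measure zero. Hence there is no relation between the null sets for different exponents: the set of $p$ for which a boundary set is null is arbitrary. Earlier results compared one exponent with $p=2$, for flat boundaries and for the disc. We also show that the sets of exponents which arise from compact boundary sets are exactly the $G_{\delta}$ sets.
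\end{abstract}
\maketitle

\section{Introduction}

A basic problem of potential theory is to decide which parts of the boundary of a domain are seen by the Dirichlet problem. For the $p$-Laplace equation $\operatorname{div}(|\nabla u|^{p-2}\nabla u)=0$ this is expressed by the $p$-harmonic measure $\omega_{p}$ (see Definition \ref{perron} and \cite[Chapter 11]{HKM93}). When $p=2$, the null sets are those of surface measure in every Lipschitz domain \cite{Dah77}, and in every chord-arc domain \cite{DJ90}.

For $p\neq 2$ the picture is different. Wolff \cite{Wol07} showed that Fatou's theorem fails in the half-plane for $p>2$, and Lewis \cite{Lew88} treated $p<2$. Using Wolff's method, Llorente, Manfredi and Wu \cite{LMW05} proved that $\omega_{p}$ is not additive on null sets in the half-plane, and that a null set can have full Lebesgue measure; for trees see \cite{KLW03}. Akman, Lewis and Vogel carried this theory over to the disc \cite{ALV22a} and extended Wolff's construction to domains with flat boundaries \cite{ALV22b}. In these works one nonlinear exponent is compared with the linear one. They leave open how $\omega_{p}$ and $\omega_{q}$ are related when both exponents differ from $2$, and we know of no earlier result on this question, even in the disc. What is known for all exponents is the size of a small ball: in a half-space, a boundary ball of radius $\delta$ has $p$-harmonic measure comparable to $\delta^{\alpha(p)}$ for some $\alpha(p)>0$ \cite{LV13}, \cite{LMTW19}. Llorente \cite{Llo26} recently proved the same in the unit ball, up to a logarithmic factor.

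Our main theorem settles the question for all exponents at once. It applies to chord-arc domains (see Definition \ref{chordarc}), a class which contains every bounded Lipschitz domain.

\begin{theorem}\label{mainthm}
Let $n\geq 2$ and let $\Omega\subset\R^{n}$ be a bounded chord-arc domain. Then there are pairwise disjoint $F_{\sigma}$ sets $E_{p}\subset\bd$, $1<p<\infty$, such that for every $p$:
\begin{itemize}
\item We have $\omega_{p}(\bd\setminus E_{p})=0$ and $\omega_{p}(E_{p})=1$. In particular $\omega_{q}(E_{p})=0$ for all $q\neq p$.
\item If $F\colon\bd\to[-\infty,\infty]$ agrees on $E_{p}$ with a function $g\in C(\bd)$, then the upper and lower Perron solutions of $F$ for the exponent $p$ both equal the $p$-harmonic extension of $g$.
\end{itemize}
\end{theorem}

Given any set $P\subset(1,\infty)$, the set $E=\bigcup_{p\in P}E_{p}$ therefore satisfies $\omega_{p}(E)=1$ for $p\in P$ and $\omega_{p}(E)=0$ for $p\notin P$. It is a Borel set whenever $P$ is. Compact boundary sets are subject to exactly one restriction. In Theorem \ref{thm:char} we show that a set of exponents has the form $\{p:\omega_{p}(K)=0\}$, with $K\subset\bd$ compact, if and only if it is a $G_{\delta}$ set.

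We next fix our terminology and note two more consequences of Theorem \ref{mainthm}. A function is $p$-harmonic if it is a continuous weak solution of the $p$-Laplace equation. A lower semicontinuous function with values in $(-\infty,\infty]$, not identically infinite in any component, is $p$-superharmonic if it satisfies the comparison principle with respect to $p$-harmonic functions on relatively compact subdomains.

\begin{definition}\label{perron}
Let $\Omega\subset\R^{n}$ be a bounded domain and $F\colon\bd\to[-\infty,\infty]$. The upper class of $F$ consists of the $p$-superharmonic functions $v$ in $\Omega$ which are bounded below and satisfy
\[\liminf_{x\to\xi}v(x)\geq F(\xi)\quad\text{for all }\xi\in\bd.\]
The upper Perron solution $\overline{H}_{p}F$ is the pointwise infimum of this class, and the lower Perron solution is $\underline{H}_{p}F=-\overline{H}_{p}(-F)$. The $p$-harmonic measure of $E\subset\bd$ is the function $\omega_{p}(E)=\overline{H}_{p}\chi_{E}$.
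\end{definition}

One always has $\underline{H}_{p}F\leq\overline{H}_{p}F$. The function $\omega_{p}(E)$ is $p$-harmonic with values in $[0,1]$, so it vanishes either everywhere or nowhere. It should not be confused with the Riesz measure of a $p$-harmonic Green function, which goes by the same name \cite{BL05}.

We write $d(x)=\dist(x,\bd)$. Balls $B(x,r)$ are open, and $\Lip(g)$ is the Lipschitz constant of $g$ for the Euclidean distance.

\begin{definition}\label{chordarc}
A bounded domain $\Omega\subset\R^{n}$ is a chord-arc domain if there are $0<\kappa<1/10$ and $C_{0}\geq 1$ with the following properties, where $\xi\in\bd$ and $0<r\leq\diam\Omega$ are arbitrary.
\begin{itemize}
\item Each of $B(\xi,r)\cap\Omega$ and $B(\xi,r)\setminus\cl$ contains a ball of radius $2\kappa r$, called a corkscrew ball.
\item Any $x,y\in\Omega$ are joined by a chain of successively intersecting balls whose doubles lie in $\Omega$. The number of balls is bounded by an increasing function of $|x-y|/\min\{d(x),d(y)\}$.
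\item We have $C_{0}^{-1}r^{n-1}\leq\mathcal{H}^{n-1}(\bd\cap B(\xi,r))\leq C_{0}r^{n-1}$.
\end{itemize}
\end{definition}

From \cite{HKM93} we use the comparison principle, Harnack's inequality and convergence theorem, the pasting lemma, and the regularity of domains with exterior corkscrew balls. Thus, in a chord-arc domain, every $g\in C(\bd)$ has a unique $p$-harmonic extension $H_{p}g\in C(\cl)$. The operator $H_{p}$ is order preserving and $H_{p}(ag+b)=aH_{p}g+b$ for $a,b\in\R$, but it is not additive.

By \cite{DJ90}, the set $E_{2}$ of Theorem \ref{mainthm} has full surface measure. So a single set of full surface measure is null for every $p\neq 2$. This extends the singularity with respect to Lebesgue measure found in \cite{LMW05} to balls and Lipschitz domains in every dimension. Also, given any family of functions $g_{p}\in C(\bd)$, we may put $F=g_{p}$ on $E_{p}$ and $F=0$ elsewhere. This one boundary function has Perron solution $H_{p}g_{p}$ for every $p$.

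The idea of the construction is as follows. We spread boundary balls of radius $\delta r$ at mutual distance about $r$, with centres at which $\bd$ is flat at most scales, and call this a layer. Seen from inside the domain, a layer has $p$-harmonic measure roughly $\delta^{\alpha(p)}$. Layers at very different scales $r$ behave like independent events. A block of $\delta^{-s}$ layers is therefore almost certainly missed if $\alpha(p)>s$, and almost certainly hit if $\alpha(p)<s$. As $\alpha$ is strictly decreasing, a sequence of such blocks lets us read off $p$ from a typical boundary point.

The use of widely separated scales as a substitute for linearity is due to Wolff \cite{Wol07}, and was applied to $\omega_{p}$ in \cite{LMW05}. Those arguments rely on periodic boundary data; ours use the maximum principle instead, which is why rough boundaries are allowed. Comparison with homogeneous singular solutions is used as in \cite{LV13}, \cite{LMTW19}, \cite{Llo26}. Dense insertion of thin bumps with summable errors, turning a degree of homogeneity into a threshold for $p$, also appears in the weights of \cite{DMS15}.

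\section{Construction of the sets}

From now on $\Omega$ is a fixed chord-arc domain, rescaled so that $\diam\Omega=100$. Positive constants $c,C$ may change from line to line and depend only on $p$ and $\Omega$. The layers and blocks defined in this section do not depend on $p$.

Let $m\geq 1$ be an integer. We say that $\xi\in\bd$ is $m$-flat at scale $R$ if there is a unit vector $\nu$ such that, for $x\in B(\xi,R)$,
\begin{equation}\label{flat}
(x-\xi)\cdot\nu>2^{-m}R\ \Longrightarrow\ x\in\Omega,\qquad (x-\xi)\cdot\nu<-2^{-m}R\ \Longrightarrow\ x\notin\cl.
\end{equation}

\begin{lemma}\label{goodpoints}
For every $m$ there is an integer $N(m)\geq 0$ with the following property. If $\zeta\in\bd$ and $0<r\leq 1$, then some $\xi\in\bd\cap B(\zeta,r)$ is $m$-flat at scale $2^{-j}r$ for all but at most $N(m)$ integers $j\geq 0$.
\end{lemma}

\begin{proof}
Let $\beta(\xi,t)$ be the least $\beta$ such that $\bd\cap B(\xi,t)$ lies within distance $\beta t$ of a hyperplane. The boundary of a chord-arc domain is uniformly rectifiable \cite{DJ90}, so it satisfies the weak geometric lemma \cite{DS93}. This states that for every $\varepsilon>0$ there is $C_{\varepsilon}$, independent of $\zeta$ and $r$, with
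\begin{equation}\label{wgl}
\int_{\bd\cap B(\zeta,2r)}\int_{0}^{2r}\chi_{\{\beta(\xi,t)>\varepsilon\}}\frac{\dd t}{t}\dd\mathcal{H}^{n-1}(\xi)\leq C_{\varepsilon}r^{n-1}.
\end{equation}
Take $\varepsilon=\frac14\min\{2^{-m},\kappa\}$ and suppose $\beta(\xi,t)\leq\varepsilon$ for some $t\in[R,2R]$, where $R\leq 1$. Then $\bd\cap B(\xi,R)$ lies in a slab $\{|(x-\xi)\cdot\nu|\leq 4\varepsilon R\}$. The two parts of $B(\xi,R)$ outside the slab are connected and miss $\bd$. Neither corkscrew ball fits in the slab, so one part lies in $\Omega$ and the other lies outside $\cl$. Hence $\xi$ is $m$-flat at scale $R$.

It follows that each $j$ for which $\xi$ is not $m$-flat at scale $2^{-j}r$ contributes $\log 2$ to the inner integral in \eqref{wgl}. The average number of such $j$, over $\xi\in\bd\cap B(\zeta,r)$, is thus at most $C_{0}C_{\varepsilon}/\log 2$.
\end{proof}

A point with the flatness property in Lemma \ref{goodpoints} will be called $(m,r)$-good. We set
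\begin{equation}\label{delta}
J(m)=m(N(m)+1),\qquad \delta(m)=2^{-mJ(m)}\leq 2^{-m^{2}}.
\end{equation}
Given $m$ and $0<r\leq 1$, choose a maximal $5r$-separated subset of $\bd$ and move each of its points by less than $r$ to an $(m,r)$-good point. This gives a finite set $Z$ whose points are more than $3r$ apart, and every point of $\bd$ is within $6r$ of $Z$. The Lipschitz function $f\colon\bd\to[0,1]$ given by
\[f(y)=\min\left\{1,\left(2-\frac{2\dist(y,Z)}{\delta(m)r}\right)^{+}\right\}\]
is called an $(m,r)$-layer with centres $Z$. It equals $1$ where $\dist(y,Z)\leq\delta(m)r/2$ and vanishes where $\dist(y,Z)\geq\delta(m)r$.

Let $(s_{i})_{i\geq 1}$ be a sequence of positive rationals in which every positive rational occurs infinitely often, and put $\delta_{i}=\delta(i^{2})$. Split the positive integers into consecutive intervals $I_{1},I_{2},\dots$, called blocks, with
\[|I_{i}|=\lceil\delta_{i}^{-s_{i}}\rceil.\]
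Let $k(i)=\min I_{i}$, so that $k(i)\geq i$. We choose layers $f_{1},f_{2},\dots$ inductively. Once $f_{j}$ is known for $j<k$, we set
\[L_{k}=k+\sum_{j<k}\Lip(f_{j}),\qquad r_{k}=(2^{k}L_{k})^{-k},\]
and let $f_{k}$ be an $(i^{2},r_{k})$-layer, where $k\in I_{i}$. Then $r_{k}\leq 2^{-i}$ for $k\in I_{i}$. Moreover, for any fixed $C,\gamma>0$ and all sufficiently large $k$ and $i$,
\begin{equation}\label{small}
CL_{k}r_{k}^{\gamma}\leq 2^{-k},\qquad 2\delta_{i}^{1/i}\leq 2^{-i}.
\end{equation}
The points which miss the $i$-th block are recorded by the function
\[h_{i}=\prod_{k\in I_{i}}(1-f_{k}).\]
We will often use that the Lipschitz constant of a product of $[0,1]$-valued functions is at most the sum of their Lipschitz constants.

To assign boundary points to exponents we need the singular solutions in a half-space. By \cite[Theorem 1.2]{LMTW19} (see also \cite{Aro86}, \cite{PV09}), for each $p$ there are a unique $\alpha=\alpha(p)>0$ and a decreasing function $\varphi\in C^{2}[0,\pi/2]$, positive on $[0,\pi/2)$, with
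\[\varphi(0)=1,\quad\varphi'(0)=0,\quad\varphi(\pi/2)=0,\quad\varphi'(\pi/2)<0,\]
such that
\[\Phi_{\nu}(x)=|x|^{-\alpha}\varphi(\theta)\]
is $p$-harmonic in $\{x\cdot\nu>0\}$. Here $\nu$ is a unit vector and $\theta$ is the angle between $x$ and $\nu$. On $(0,\pi/2)$ the function $\varphi$ solves
\begin{multline}\label{ode}
[(p-1)\varphi'^{2}+\alpha^{2}\varphi^{2}]\varphi''+\alpha[(2p-3)\alpha+p-n]\varphi\varphi'^{2}\\
+\alpha^{3}[(p-1)\alpha+p-n]\varphi^{3}+(n-2)(\varphi'^{2}+\alpha^{2}\varphi^{2})\varphi'\cot\theta=0.
\end{multline}
For $n=2$ the next lemma can be read off from the explicit formula for $\alpha$ in \cite{Aro86}, \cite{LV13}. We include a proof for all $n$.

\begin{lemma}\label{monotone}
The function $\alpha$ is continuous and strictly decreasing on $(1,\infty)$.
\end{lemma}

\begin{proof}
Let $\psi\in C^{1}[0,\pi/2]$ be the argument of the nonzero vector $(\alpha\varphi,-\varphi')$. Then $\psi(0)=0$, $\psi(\pi/2)=\pi/2$, and $0\leq\psi<\pi/2$ on $[0,\pi/2)$. Put $t=1/(p-1)$ and
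\[A(\theta,\psi)=(n-1)\cos^{2}\psi+(n-2)\sin\psi\cos\psi\cot\theta.\]
Substituting $\varphi'/\varphi=-\alpha\tan\psi$ in \eqref{ode} gives
\begin{equation}\label{angle}
\alpha+\cos^{2}\psi-\psi'\sin^{2}\psi=tQ,\qquad\text{where } Q=\psi'\cos^{2}\psi+A(\theta,\psi).
\end{equation}
The function $Q$ extends continuously to $[0,\pi/2]$, with
\begin{equation}\label{atzero}
Q(0)=(n-1)(1+\psi'(0)),\qquad tQ(0)=\alpha+1.
\end{equation}
Eliminating $\psi'$ from \eqref{angle} we find
\[(\sin^{2}\psi+t\cos^{2}\psi)Q=(\alpha+\cos^{2}\psi)\cos^{2}\psi+A(\theta,\psi)\sin^{2}\psi.\]
Hence $Q>0$ on $[0,\pi/2)$.

Now take two exponents $p_{1},p_{2}$ and label the corresponding objects by $1$ and $2$. We claim that
\[D(\theta)=\alpha_{2}-\alpha_{1}-(t_{2}-t_{1})Q_{1}(\theta)\]
has a zero in $[0,\pi/2)$. By \eqref{angle} we have $\psi_{2}'=G(\theta,\psi_{2})$, where
\[G(\theta,\psi)=\frac{\alpha_{2}+\cos^{2}\psi-t_{2}A(\theta,\psi)}{\sin^{2}\psi+t_{2}\cos^{2}\psi}\]
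is smooth on $(0,\pi/2]\times\R$. Equation \eqref{angle} for $p_{1}$ shows that $G(\theta,\psi_{1})-\psi_{1}'$ equals $D/(\sin^{2}\psi_{1}+t_{2}\cos^{2}\psi_{1})$. Therefore $w=\psi_{2}-\psi_{1}$ satisfies
\[w'=Bw+\frac{D}{\sin^{2}\psi_{1}+t_{2}\cos^{2}\psi_{1}}\]
with a coefficient $B$ which is continuous on $(0,\pi/2]$. Also $w(0)=0$, and \eqref{atzero} gives $t_{2}(n-1)w'(0)=D(0)$. If $D>0$ on $[0,\pi/2)$, then $w(\theta)>0$ for small $\theta>0$, and variation of constants yields $w(\pi/2)>0$. This is false, since $w(\pi/2)=0$. The case $D<0$ is excluded in the same way, which proves the claim.

Thus $\alpha_{2}-\alpha_{1}=(t_{2}-t_{1})Q_{1}(\theta)$ for some $\theta\in[0,\pi/2)$. Positivity of $Q_{1}$ gives strict monotonicity, and boundedness of $Q_{1}$ gives continuity at $p_{1}$.
\end{proof}

We measure the disagreement between a boundary point and the exponent $p$ at the $i$-th block by
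\[e_{i,p}=\begin{cases}1-h_{i}&\text{if }\alpha(p)>s_{i}+2/i,\\ h_{i}&\text{if }\alpha(p)<s_{i}-2/i,\\ 0&\text{otherwise,}\end{cases}\]
and we define
\[E_{p}=\{\xi\in\bd: e_{i,p}(\xi)\leq 1/3\text{ for all sufficiently large }i\}.\]

\begin{proposition}\label{disjoint}
Each map $(\xi,p)\mapsto e_{i,p}(\xi)$ is lower semicontinuous. The sets $E_{p}$ are pairwise disjoint $F_{\sigma}$ sets, and $\bigcup_{p\in P}E_{p}$ is Borel for every Borel set $P\subset(1,\infty)$.
\end{proposition}

\begin{proof}
Since $\alpha$ is continuous, the first two cases in the definition of $e_{i,p}$ are open conditions on $p$. This gives lower semicontinuity. Hence $\{(\xi,p):\xi\in E_{p}\}$ and all its sections are $F_{\sigma}$ sets.

If $p<q$, Lemma \ref{monotone} provides a rational $s$ with $\alpha(q)<s<\alpha(p)$. For all large $i$ with $s_{i}=s$ we have $e_{i,p}+e_{i,q}=1$, so $E_{p}\cap E_{q}=\varnothing$. Finally, $\bigcup_{p\in P}E_{p}$ is an injective projection of a Borel set, so it is Borel by the Lusin--Souslin theorem.
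\end{proof}

\section{A block is missed for small $p$}

In this section and the next we fix $p$ and write $\alpha=\alpha(p)$. By a solution we mean a function in $C(\cl)$ which is $p$-harmonic in $\Omega$. Our aim here is to show that adding $1-h_{i}$ to the boundary data has little effect when $\alpha>s_{i}+2/i$. We start with two standard estimates, which we prove in order to keep track of their dependence on $p$.

\begin{lemma}\label{annulus}
There are $\eta,\gamma\in(0,1)$ and $C$ such that the following hold for every $\xi\in\bd$.
\begin{itemize}
\item[(1)] Let $0<r\leq 1$, $S\geq 0$ and $U=\{\kappa r<|x-\xi|<2r\}$. If a solution $u$ satisfies $u\leq S$ on $\Omega\cap U$ and $u\leq 0$ on $\bd\cap U$, then $u\leq\eta S$ on $\cl\cap\partial B(\xi,r)$.
\item[(2)] If $g$ is Lipschitz on $\bd$, then $|H_{p}g(x)-g(\xi)|\leq C\Lip(g)|x-\xi|^{\gamma}$ for all $x\in\cl$.
\end{itemize}
The constants can be chosen uniformly for $p$ in a compact subset of $(1,\infty)$.
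\end{lemma}

\begin{proof}
Let $v=S-u^{+}$ in $\Omega\cap U$ and $v=S$ in $U\setminus\Omega$. By the pasting lemma $v$ is a continuous, nonnegative, $p$-superharmonic function in $U$. Put $\rho=\kappa r/5$ and $\Sigma=\{2\kappa r\leq|x-\xi|\leq r\}$. For $z\in\Sigma$ we have $\overline{B}(z,4\rho)\subset U$. Comparison with the radial $p$-harmonic function in $\{\rho<|x-z|<4\rho\}$ gives
\[\min_{\overline{B}(z,2\rho)}v\geq c\min_{\overline{B}(z,\rho)}v,\]
where $c\in(0,1)$ depends continuously on $p$. The centre $z_{0}$ of the exterior corkscrew ball in $B(\xi,r)$ belongs to $\Sigma$, and $v=S$ on $\overline{B}(z_{0},\rho)$. As $n\geq 2$, any point of $\partial B(\xi,r)$ can be reached from $z_{0}$ by a bounded number of steps of length at most $\rho$ within $\Sigma$. This proves (1).

For (2), write $L=\Lip(g)$ and $t=|x-\xi|$. We have $|H_{p}g-g(\xi)|\leq 100L$, so we may assume $0<t\leq 1$. The solution $u=H_{p}g-g(\xi)-2L\sqrt{t}$ is nonpositive on $\bd\cap B(\xi,2\sqrt{t})$. Let $S(r)$ be the maximum of $u^{+}$ on $\cl\cap\overline{B}(\xi,r)$. By (1) and the maximum principle, $S(r)\leq\eta S(2r)$ for $r\leq\sqrt{t}$. Iteration gives $u(x)\leq 100L\eta^{\log_{2}(1/\sqrt{t})}$. This is the required upper bound, and the lower bound follows on replacing $g$ by $-g$.
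\end{proof}

Near a good point, the influence of a small boundary ball decays at almost the same rate as in a half-space.

\begin{lemma}\label{upperdecay}
Let $m$ be sufficiently large, depending on $p$ and $\Omega$. Let $\delta=\delta(m)$, $0<r\leq 1$, and let $\xi$ be $(m,r)$-good. Suppose a solution $u$ satisfies $u\leq 1$ on $\cl\cap\overline{B}(\xi,r)$, and $u\leq 0$ both on $\cl\cap\partial B(\xi,r)$ and on $\bd\cap\{\delta r\leq|x-\xi|\leq r\}$. Then
\[u\leq\delta^{\alpha-C/m}\quad\text{on }\cl\cap\{\kappa r\leq|x-\xi|\leq r\}.\]
\end{lemma}

\begin{proof}
Take $\xi=0$ and write $M=2^{m}$, $J=J(m)$ and $\rho_{j}=M^{-j}r$, so that $\rho_{J}=\delta r$. We assume $M\geq 4/\kappa$. For $\delta r\leq t\leq r$ let $\mu(t)$ be the maximum of $u^{+}$ on $\cl\cap\{t\leq|x|\leq r\}$. Then $\mu$ is nonincreasing and at most $1$. By the maximum principle, the maximum is attained on the sphere $\{|x|=t\}$.

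Suppose $1\leq j<J$ and that $0$ is $m$-flat at scale $R=\rho_{j}$, with direction $\nu$. Put $\rho=\rho_{j+1}$. By \eqref{flat}, the closure of $W=\Omega\cap\{\rho<|x|<R\}$ lies in $\{x\cdot\nu\geq-\rho\}$. So $V(x)=\Phi_{\nu}(x+2\rho\nu)$ is positive and $p$-harmonic near $\overline{W}$. When $|x|=\rho$, the vector $x+2\rho\nu$ has length at most $3\rho$ and makes an angle at most $\pi/6$ with $\nu$; hence $V(x)\geq c\rho^{-\alpha}$. The comparison principle gives
\[u\leq\mu(R)+C\mu(\rho)\rho^{\alpha}V\quad\text{on }\overline{W}.\]
On $\{|x|=\kappa R\}$ we have $|x+2\rho\nu|\geq\kappa R/2$, and so
\[\mu(\kappa R)\leq\mu(R)+CM^{-\alpha}\mu(\rho).\]
Since $\kappa R\geq\delta r$ and $2R\leq r$, Lemma \ref{annulus}(1) gives $\mu(R)\leq\eta\mu(\kappa R)$. Absorbing this term, we obtain
\[\mu(\rho_{j})\leq C_{1}M^{-\alpha}\mu(\rho_{j+1})\]
with $C_{1}\geq 1$ depending only on $p$ and $\Omega$.

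This estimate holds for at least $J-1-N(m)=J-J/m$ of the indices $1\leq j<J$. For the others we use $\mu(\rho_{j})\leq\mu(\rho_{j+1})$. Therefore
\[\mu(\kappa r)\leq\mu(\rho_{1})\leq C_{1}^{J}M^{-\alpha(J-J/m)}=\delta^{\alpha-(\alpha+\log_{2}C_{1})/m}.\qedhere\]
\end{proof}

Although a layer consists of many balls, its total effect obeys the same bound.

\begin{lemma}\label{upperlayer}
Let $m$ be sufficiently large, let $f$ be an $(m,r)$-layer and let $g$ be Lipschitz on $\bd$. Then, for $x\in\Omega$ with $d(x)\geq r$,
\[H_{p}(g+f)(x)\leq H_{p}g(x)+\delta(m)^{\alpha-C/m}+C\Lip(g)r^{\gamma}.\]
\end{lemma}

\begin{proof}
Let $u=H_{p}(g+f)$ and $v=H_{p}g$, so that $0\leq u-v\leq 1$. Let $Z$ be the set of centres of $f$, and let $S$ be the maximum of $u-v$ on $\cl\setminus\bigcup_{\xi\in Z}B(\xi,r)$. It suffices to bound $S$. We have $u=v$ on the part of $\bd$ outside these balls. By the comparison principle, $S=u(y)-v(y)$ for some $\xi\in Z$ and some $y\in\cl\cap\partial B(\xi,r)$.

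By Lemma \ref{annulus}(2), $|v-g(\xi)|\leq\varepsilon$ on $\cl\cap\overline{B}(\xi,2r)$, where $\varepsilon=C\Lip(g)r^{\gamma}$. On this set the solution $w=u-g(\xi)-\varepsilon$ satisfies
\[w\leq u-v\leq w+2\varepsilon.\]
In particular $w\leq 1$ there. Write $\delta=\delta(m)$. Since the other centres are more than $3r$ away from $\xi$, we also have
\[w\leq S\ \text{ on }\cl\cap\{r\leq|x-\xi|\leq 2r\},\qquad w\leq 0\ \text{ on }\bd\cap\{\delta r\leq|x-\xi|\leq 2r\}.\]
Lemma \ref{upperdecay}, applied to $w-S$, now shows that $w\leq S+\delta^{\alpha-C/m}$ on the whole of $\cl\cap\{\kappa r\leq|x-\xi|\leq 2r\}$. By Lemma \ref{annulus}(1),
\[S\leq w(y)+2\varepsilon\leq\eta\bigl(S+\delta^{\alpha-C/m}\bigr)+2\varepsilon.\]
Hence $S\leq(\delta^{\alpha-C/m}+2\varepsilon)/(1-\eta)$. As $\delta^{-1/m}\geq 2$, the factor $1/(1-\eta)$ can be absorbed by increasing $C$.
\end{proof}

\begin{proposition}\label{missed}
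The following holds for all sufficiently large $i$, depending only on $p$ and $\Omega$. Suppose $\alpha>s_{i}+2/i$ and $\Lip(g)\leq L_{k(i)}$. Then, for $x\in\Omega$ with $d(x)\geq 2^{-i}$,
\[H_{p}(g+1-h_{i})(x)\leq H_{p}g(x)+2^{2-i}.\]
\end{proposition}

\begin{proof}
We have $1-h_{i}\leq\sum_{k\in I_{i}}f_{k}$, and we add these layers one at a time. For $k\in I_{i}$, the function $g+\sum_{k(i)\leq j<k}f_{j}$ has Lipschitz constant at most $L_{k}$. Apply Lemma \ref{upperlayer} with $m=i^{2}$, taking $i$ so large that $C/i^{2}\leq 1/i$. By \eqref{small}, adding $f_{k}$ increases the value of the solution at $x$ by at most $\delta_{i}^{\alpha-1/i}+2^{-k}$. The total increase is at most
\[2\delta_{i}^{-s_{i}}\delta_{i}^{\alpha-1/i}+\sum_{k\geq i}2^{-k}\leq 2\delta_{i}^{1/i}+2^{1-i}\leq 2^{2-i}.\qedhere\]
\end{proof}

\section{A block is hit for large $p$}

We now prove the matching statement for $h_{i}$ when $\alpha<s_{i}-2/i$. This requires a lower bound for the effect of a layer. For $\xi\in\bd$ and $0<t\leq 1$ consider the compact set
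\[T(\xi,t)=\{x\in\Omega:|x-\xi|\leq 10t,\ d(x)\geq\kappa t\}.\]
If $t/2\leq s\leq t$, then the centre of the interior corkscrew ball in $B(\xi,s)$ belongs to both $T(\xi,s)$ and $T(\xi,t)$.

\begin{lemma}\label{harnack}
There is $\Lambda>10$, depending only on $\Omega$, with the following property. Let $\xi\in\bd$, $0<r\leq 1$, and let $u$ be a solution with $u\geq 0$ on $\Omega\cap B(\xi,\Lambda r)$. Put $\lambda(t)=\min_{T(\xi,t)}u$. Then for $0<t\leq r$:
\begin{itemize}
\item[(1)] $\lambda(t)\geq cu(x)$ for every $x\in T(\xi,t)$.
\item[(2)] $\lambda(t)\geq c\lambda(s)$ whenever $t/2\leq s\leq t$.
\item[(3)] $\lambda(t)\geq c$ if $u\geq 1$ on $\bd\cap B(\xi,t/2)$.
\end{itemize}
\end{lemma}

\begin{proof}
Two points of $T(\xi,t)$ are joined by a chain of boundedly many balls whose doubles lie in $\Omega$. On each such ball $d$ varies by a factor of at most $3$ and is at least the radius. So the doubled balls lie in $B(\xi,\Lambda t)$ for a suitable $\Lambda$, and Harnack's inequality gives (1). Applying (1) at a point of $T(\xi,s)\cap T(\xi,t)$ gives (2).

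For (3), apply Lemma \ref{annulus}(1) to $1-u$ with radius $t/4$. Together with the maximum principle, it shows that $u\geq 1-\eta$ on $\Omega\cap B(\xi,t/4)$. This set meets $T(\xi,t/4)$, so (3) follows from (1) and (2).
\end{proof}

\begin{lemma}\label{lowerdecay}
Let $m$ be sufficiently large, depending on $p$ and $\Omega$. Let $\delta=\delta(m)$, $0<r\leq 1$, and let $\xi$ be $(m,r)$-good. If a solution $u$ satisfies $u\geq 0$ on $\Omega\cap B(\xi,\Lambda r)$ and $u\geq 1$ on $\bd\cap B(\xi,\delta r/2)$, then
\[u\geq\delta^{\alpha+C/m}\quad\text{on }T(\xi,r).\]
\end{lemma}

\begin{proof}
Take $\xi=0$, let $M$, $J$, $\rho_{j}$ be as in the proof of Lemma \ref{upperdecay}, and let $\lambda$ be as in Lemma \ref{harnack}. Then $\lambda(\rho_{J})\geq c$. Put $\tau=2^{-1-1/\alpha}$ and assume $M>\max\{12,1/\tau\}$.

Suppose $0\leq j<J$ and that $0$ is $m$-flat at scale $R=\rho_{j}$, with direction $\nu$. Put $\rho=\rho_{j+1}$ and $z=3\rho\nu$. By \eqref{flat}, $\Omega$ contains $B(0,R)\cap\{x\cdot\nu>\rho\}$. It follows that $\overline{B}(z,\rho)\subset T(0,\rho)$, and that the closure of
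\[W=\{x:(x-z)\cdot\nu>0,\ \rho<|x-z|<R/2\}\]
lies in $\Omega\cap B(0,R)$. We claim that
\[u(x)\geq\lambda(\rho)\rho^{\alpha}\bigl(\Phi_{\nu}(x-z)-(R/2)^{-\alpha}\bigr)\quad\text{for }x\in W.\]
Indeed, the right hand side is at most $\lambda(\rho)$ where $|x-z|=\rho$, and is nonpositive on the rest of $\partial W$. So the claim follows by comparison.

The point $y=z+\tau R\nu$ belongs to $W$, and $\Phi_{\nu}(y-z)=2(R/2)^{-\alpha}$. Hence $u(y)\geq M^{-\alpha}\lambda(\rho)$. Moreover $|y|\leq\min\{4\tau R,3R/4\}$ and $d(y)\geq\min\{\tau R,R/4\}\geq\kappa\tau R$, so $y\in T(0,\tau R)$. Parts (1) and (2) of Lemma \ref{harnack} now give
\[\lambda(\rho_{j})\geq c_{1}M^{-\alpha}\lambda(\rho_{j+1})\]
with $c_{1}\in(0,1)$ depending only on $p$ and $\Omega$.

We may take $c_{1}$ smaller than the constants in Lemma \ref{harnack}. There are at most $N(m)\leq J/m$ remaining indices, and for each of them $m$ applications of Lemma \ref{harnack}(2) give $\lambda(\rho_{j})\geq c_{1}^{m}\lambda(\rho_{j+1})$. Altogether
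\[\lambda(r)\geq c_{1}^{2J+1}M^{-\alpha J}\geq\delta^{\alpha+C/m}.\qedhere\]
\end{proof}

\begin{lemma}\label{lowerlayer}
Let $m$ be sufficiently large, let $f$ be an $(m,r)$-layer, and let $b=\delta(m)^{\alpha+C/m}$ be the bound in Lemma \ref{lowerdecay}. Suppose $g$ and $h$ are $L$-Lipschitz on $\bd$ and $h\geq 0$. Then, for $x\in\Omega$ with $d(x)\geq r$,
\[H_{p}(g+hf)(x)\geq H_{p}(g+bh)(x)-CLr^{\gamma}.\]
\end{lemma}

\begin{proof}
Let $u=H_{p}(g+hf)$ and $v=H_{p}(g+bh)$. By the comparison principle in $\{x\in\Omega:d(x)>r\}$, we may assume $d(x)=r$. Choose a centre $\xi$ of $f$ with $|x-\xi|\leq 7r$; then $x\in T(\xi,r)$. Since $b\leq 1$, Lemma \ref{annulus}(2) gives a number $\varepsilon=CLr^{\gamma}$, which we take to be at least $2Lr$, such that
\[|H_{p}g-g(\xi)|\leq\varepsilon,\qquad|v-g(\xi)-bh(\xi)|\leq\varepsilon\qquad\text{on }\cl\cap B(\xi,\Lambda r).\]

Consider the solution $w=u-g(\xi)+\varepsilon$. It is nonnegative on $\Omega\cap B(\xi,\Lambda r)$, because $u\geq H_{p}g$. On $\bd\cap B(\xi,\delta(m)r/2)$ we have $u=g+h$, and hence $w\geq h(\xi)$. Lemma \ref{lowerdecay}, applied to $w/h(\xi)$, gives $w(x)\geq bh(\xi)$; this is also true if $h(\xi)=0$. Therefore
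\[u(x)\geq g(\xi)+bh(\xi)-\varepsilon\geq v(x)-2\varepsilon.\qedhere\]
\end{proof}

\begin{proposition}\label{hit}
The following holds for all sufficiently large $i$, depending only on $p$ and $\Omega$. Suppose $\alpha<s_{i}-2/i$ and $\Lip(g)\leq L_{k(i)}$. Then, for $x\in\Omega$ with $d(x)\geq 2^{-i}$,
\[H_{p}(g+h_{i})(x)\leq H_{p}g(x)+2^{2-i}.\]
\end{proposition}

\begin{proof}
Let $b$ be as in Lemma \ref{lowerlayer} with $m=i^{2}$. For large $i$ we have $b\geq\delta_{i}^{\alpha+1/i}$. For $k\in I_{i}$ put $\Pi_{k}=\prod_{k(i)\leq j<k}(1-f_{j})$. If $0\leq a\leq 1$, then both $-g-a\Pi_{k}$ and $a\Pi_{k}$ are $L_{k}$-Lipschitz. We apply Lemma \ref{lowerlayer} to this pair and the layer $f_{k}$, and change signs. With \eqref{small} this gives
\[H_{p}\bigl(g+a\Pi_{k}(1-f_{k})\bigr)(x)\leq H_{p}\bigl(g+a(1-b)\Pi_{k}\bigr)(x)+2^{-k}.\]
Starting from the last index of $I_{i}$ and $a=1$, we remove the factors of $h_{i}$ one at a time. The result is
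\[H_{p}(g+h_{i})(x)\leq H_{p}g(x)+(1-b)^{|I_{i}|}+2^{1-i}.\]
It remains to note that
\[(1-b)^{|I_{i}|}\leq\frac{1}{b|I_{i}|}\leq\delta_{i}^{s_{i}-\alpha-1/i}\leq\delta_{i}^{1/i}\leq 2^{-i}.\qedhere\]
\end{proof}

\section{The set $E_{p}$ carries $p$-harmonic measure}

Since $\omega_{p}$ is not subadditive, we cannot finish with the Borel--Cantelli lemma. Instead we use that Propositions \ref{missed} and \ref{hit} allow all earlier blocks to be present in the boundary data.

\begin{proposition}\label{barrier}
For every $p$ there is $l_{p}$ with the following property. If $l\geq l_{p}$ is an integer and $\Lip(g)\leq l$, then there is a $p$-harmonic function $u\geq H_{p}g$ in $\Omega$ such that
\begin{align}
u(x)&\leq H_{p}g(x)+2^{3-l}&&\text{if }x\in\Omega,\ d(x)\geq 2^{-l},\label{inside}\\
\liminf_{x\to\xi}u(x)&\geq g(\xi)+\sum_{i\geq l}e_{i,p}(\xi)&&\text{if }\xi\in\bd.\label{outside}
\end{align}
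\end{proposition}

\begin{proof}
Choose $l_{p}$ so that Propositions \ref{missed} and \ref{hit} apply for all $i\geq l_{p}$, and so that $d(x)\geq 2^{-l_{p}}$ for some $x\in\Omega$. For $i\geq l$ put $g_{i}=g+\sum_{l\leq j<i}e_{j,p}$. Then
\[\Lip(g_{i})\leq l+\sum_{k<k(i)}\Lip(f_{k})\leq L_{k(i)}.\]
In each of the three cases in the definition of $e_{i,p}$ we therefore have
\[H_{p}g_{i}(x)\leq H_{p}g_{i+1}(x)\leq H_{p}g_{i}(x)+2^{2-i}\quad\text{if }d(x)\geq 2^{-l}.\]
The increasing sequence $H_{p}g_{i}$ thus has a limit $u$ satisfying \eqref{inside}, and $u$ is $p$-harmonic by Harnack's convergence theorem. Since $u\geq H_{p}g_{i}$ and $H_{p}g_{i}$ is continuous on $\cl$, the left side of \eqref{outside} is at least $g_{i}(\xi)$ for every $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The sets $E_{p}$ are pairwise disjoint and $F_{\sigma}$ by Proposition \ref{disjoint}. Suppose first that $g$ is Lipschitz and $F\leq g$ on $E_{p}$. For large $l$ let $u$ be given by Proposition \ref{barrier}. If $\xi\notin E_{p}$, then $e_{i,p}(\xi)>1/3$ for infinitely many $i$, so the right side of \eqref{outside} is infinite. Hence $u$ belongs to the upper class of $F$. Letting $l\to\infty$ in \eqref{inside} we get $\overline{H}_{p}F\leq H_{p}g$.

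Every continuous $g$ is a uniform limit of Lipschitz functions lying above it, so the same conclusion holds for $g\in C(\bd)$. If $F=g$ on $E_{p}$, we apply it also to $-F$ and $-g$ and obtain
\[H_{p}g\leq\underline{H}_{p}F\leq\overline{H}_{p}F\leq H_{p}g.\]
This is the second assertion. The first follows by taking $F=\chi_{\bd\setminus E_{p}}$ with $g=0$, and $F=\chi_{E_{p}}$ with $g=1$.
\end{proof}

\section{Characterization of the null exponents of a compact set}

For compact sets the dependence on $p$ cannot be arbitrary, because solutions with fixed continuous boundary data vary continuously with $p$. Stability results of this kind are well known; we derive the version we need from Lemma \ref{annulus}.

\begin{lemma}\label{usc}
Let $K\subset\bd$ be compact and $x_{0}\in\Omega$. Then $p\mapsto\omega_{p}(K)(x_{0})$ is upper semicontinuous on $(1,\infty)$.
\end{lemma}

\begin{proof}
We may assume $K\neq\varnothing$. Let $g_{j}(y)=(1-j\dist(y,K))^{+}$. Each $H_{p}g_{j}$ is in the upper class of $\chi_{K}$. Conversely, let $v$ be in this class and $\varepsilon>0$. The lower limit of $v$ on $\bd$ is nonnegative and lower semicontinuous, so it exceeds $1-\varepsilon$ on a neighbourhood of $K$. By comparison, $v+\varepsilon\geq H_{p}g_{j}$ for large $j$. Thus $\omega_{p}(K)=\inf_{j}H_{p}g_{j}$. It is therefore enough to show that $p\mapsto H_{p}g(x_{0})$ is continuous for Lipschitz $g$.

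Let $p_{j}\to p$ and $u_{j}=H_{p_{j}}g$. Lemma \ref{annulus}(2) and the comparison principle in $\Omega\cap(\Omega-z)$ give
\[|u_{j}(x+z)-u_{j}(x)|\leq C\Lip(g)|z|^{\gamma}\quad\text{whenever }x,x+z\in\Omega,\]
with constants independent of $j$. So every subsequence has a further subsequence converging uniformly on $\cl$, say to $u$, and $u=g$ on $\bd$.

By \cite{JLM01}, a continuous function is $p$-harmonic if and only if it is a viscosity solution of
\[\Delta u+(p-2)|\nabla u|^{-2}\langle D^{2}u\,\nabla u,\nabla u\rangle=0,\]
where only test functions with nonzero gradient at the point of contact are used. This condition passes to uniform limits as $p_{j}\to p$: strict local extrema persist, and the operator is continuous in $p$ and in the derivatives wherever the gradient is nonzero. Hence $u=H_{p}g$, and the whole sequence converges to $H_{p}g$.
\end{proof}

\begin{theorem}\label{thm:char}
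Let $n\geq 2$, let $\Omega\subset\R^{n}$ be a bounded chord-arc domain and let $\mathcal{N}\subset(1,\infty)$. There is a compact set $K\subset\bd$ with
\[\mathcal{N}=\{p\in(1,\infty):\omega_{p}(K)=0\}\]
if and only if $\mathcal{N}$ is a $G_{\delta}$ set.
\end{theorem}

\begin{proof}
The zero set of a nonnegative upper semicontinuous function is a $G_{\delta}$ set, so necessity follows from Lemma \ref{usc}. Conversely, let $\mathcal{N}$ be a $G_{\delta}$ set and $P=(1,\infty)\setminus\mathcal{N}$. If $P$ is empty we take $K=\varnothing$. Otherwise write $P$ as an increasing union of compact sets $P_{l}$, $l\geq 1$. Fix $p_{0}\in P$ and $\zeta\in E_{p_{0}}$; this set is nonempty by Theorem \ref{mainthm}. Let $K_{l}$ be the set of $\xi\in\bd\cap\overline{B}(\zeta,1/l)$ for which there is $p\in P_{l}$ with
\[e_{i,p}(\xi)\leq 1/3\quad\text{for all }i\geq l,\]
and put $K=\{\zeta\}\cup\bigcup_{l}K_{l}$.

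\medskip
\textbf{Step 1.} $K$ is compact and $\omega_{q}(K)=0$ for $q\in\mathcal{N}$.

By the lower semicontinuity in Proposition \ref{disjoint}, $K_{l}$ is the projection of a compact subset of $\bd\times P_{l}$. As $K_{l}\subset\overline{B}(\zeta,1/l)$, the set $K$ is compact. By construction $K\subset\bigcup_{p\in P}E_{p}$. For $q\in\mathcal{N}$ it follows that $K\subset\bd\setminus E_{q}$, and Theorem \ref{mainthm} gives $\omega_{q}(K)=0$.

\medskip
\textbf{Step 2.} $\omega_{p}(K)>0$ for $p\in P$.

Fix $x_{0}\in T(\zeta,1)$ and let $g_{l}(y)=(1-l|y-\zeta|)^{+}$. The solution $2H_{p}g_{l}$ is nonnegative, and it is at least $1$ on $\bd\cap B(\zeta,1/(2l))$. Lemma \ref{harnack}(3) with $t=1/l$, followed by $\lceil\log_{2}l\rceil$ applications of Lemma \ref{harnack}(2), gives
\[H_{p}g_{l}(x_{0})\geq cl^{-C}.\]
Take $l\geq l_{p}$ so large that $p\in P_{l}$, $d(x_{0})\geq 2^{-l}$ and $cl^{-C}>3\cdot 2^{3-l}$. Let $u$ be the function given by Proposition \ref{barrier} for $g=-g_{l}/3$. Then $u\geq-1/3$, and $u(x_{0})<0$ by \eqref{inside}.

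If $\xi\in\bd\setminus K_{l}$, then either $g_{l}(\xi)=0$ or $e_{i,p}(\xi)>1/3$ for some $i\geq l$. In both cases \eqref{outside} shows that $\liminf_{x\to\xi}u(x)\geq 0$. Hence $3u$ belongs to the upper class of $-\chi_{K}$, and
\[\omega_{p}(K)(x_{0})\geq\underline{H}_{p}\chi_{K}(x_{0})\geq-3u(x_{0})>0.\qedhere\]
\end{proof}

For example, the unit sphere contains a compact set which has positive $p$-harmonic measure in the ball exactly when $p$ is rational.

\begin{remark}
Some assumption on $\Omega$ is needed in Theorem \ref{mainthm}: the centre of a punctured ball has positive $p$-harmonic measure for every $p>n$. The condition on $\mathcal{H}^{n-1}$ in Definition \ref{chordarc} entered the proofs only through Lemma \ref{goodpoints}. Both theorems therefore hold in any bounded domain which satisfies the first two conditions of that definition and the conclusion of that lemma. We do not know whether the first two conditions alone are enough.
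\end{remark}

\end{document}
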